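\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cl}{\operatorname{cl}}

\begin{document}
\title{Sharp colour bounds for rainbow matchings\\ in Dirac bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For large $n$, we determine exactly the largest $k$ such that every $k$-bounded edge colouring of a Dirac bipartite graph on $2n$ vertices has a rainbow perfect matching; it is $n/4+\Theta(\sqrt n)$. For minimum degree $\delta n$, with any $1/2\le\delta\le1$, we show that the answer is $(\delta+\sqrt{2\delta-1})n/2+o(n)$. The colourings need not be proper or locally bounded.
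\end{abstract}

\section{Introduction}

A \emph{transversal} of an $n\times n$ array is a set of cells no two of which share a row, a column or a symbol. The Ryser--Brualdi--Stein conjecture, proved for large $n$ by Montgomery~\cite{Mon}, says that a Latin square of order $n$ has a transversal of size $n-1$. An array is an edge colouring of $K_{n,n}$, and its transversals are the \emph{rainbow} matchings, those whose edges have distinct colours.

A colouring is \emph{$k$-bounded} if no colour appears on more than $k$ edges. An $n$-bounded colouring of $K_{n,n}$ need not have a rainbow matching of size $n-1$~\cite{PS}, although Chakraborti, Christoph, Hunter, Montgomery and Petrov~\cite{CCHMP} found one of size $n-o(n)$ when every colour appears $n$ times. Erd\H{o}s and Spencer~\cite{ES} obtained rainbow perfect matchings in $(n-1)/16$-bounded colourings, and the constant $1/16$ was raised to $27/256$ in~\cite{BFPS}. The constant $1-o(1)$ has been reached for proper and for locally bounded colourings~\cite{KKKO,MPS}.

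Coulson and Perarnau replaced $K_{n,n}$ by any \emph{Dirac bipartite graph}, that is, a bipartite graph with two classes of size $n$ and minimum degree at least $n/2$.

\begin{theorem}[Coulson, Perarnau~\cite{CP}]\label{thm:CP}
For some $\mu>0$ and all large $n$, every $\mu n$-bounded colouring of a Dirac bipartite graph on $2n$ vertices has a rainbow perfect matching.
\end{theorem}

Their $\mu$ is small and not explicit. They showed that $\mu\le1/4$ and raised the problem of finding the best value. For the analogous questions on Hamilton cycles, see~\cite{CP2,KMP}; there, Peng and Yan~\cite{PY} found the best constant for almost rainbow cycles in proper colourings.

We solve this problem exactly. For $n/2\le d\le n$, let $k(n,d)$ be the largest integer $k$ such that every $k$-bounded colouring of every balanced bipartite graph on $2n$ vertices with minimum degree at least $d$ has a rainbow perfect matching. Define
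$$
k^*(n,d)=\min_{a\in\mathbb N,\ n/2+1\le a\le n}\left\lceil\frac{a(a+d-n)}{2a-n-1}\right\rceil-1\;.
$$
As we check in Section~\ref{sec:final},
\begin{equation}\label{eq:kstar}
\Big|k^*(n,d)-\tfrac14\big(\sqrt{n+1}+\sqrt{2d-n+1}\big)^2\Big|\le1\;.
\end{equation}

\begin{theorem}\label{thm:exact}
There exist $c>0$ and $n_0$ such that $k(n,d)=k^*(n,d)$ whenever $n\ge n_0$ and $n/2\le d\le(1/2+c)n$. In particular, for $n\ge n_0$, every $(n/4+\sqrt n/2-1)$-bounded colouring of a Dirac bipartite graph on $2n$ vertices has a rainbow perfect matching.
\end{theorem}

Thus the best constant in Theorem~\ref{thm:CP} is $\mu=1/4$. For $n=4m(m+1)$ we get $k(n,n/2)=(m+1)^2-1$, so the $(m+1)^2$-bounded example in~\cite{CP} is optimal for large $m$. Our second result gives the best constant for every minimum degree.

\begin{theorem}\label{thm:range}
For every $\eps>0$ there exists $n_0$ such that, if $n\ge n_0$ and $d=\delta n$ with $1/2\le\delta\le1$, then
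$$
\left|k(n,d)-\frac{\delta+\sqrt{2\delta-1}}2\,n\right|\le\eps n\;.
$$
\end{theorem}

This function of $\delta$ increases from $1/4$ to $1$. Csaba~\cite{Csa} showed that it also gives the largest degree of a regular spanning subgraph that minimum degree $\delta n$ guarantees.

Both theorems rest on Theorem~\ref{thm:weights}, stated in Section~\ref{sec:weights}: a dense, expanding fractional perfect matching that gives each colour weight at most $1-\eps$ yields a rainbow perfect matching. The difficulty is that many vertices may see only a few colours. In Section~\ref{sec:almost} we give such vertices private colours and find an almost perfect matching. Combining a random assignment of private colours with the nibble is an idea of~\cite{CCHMP}; here the assignment must leave no vertex out. In Section~\ref{sec:abs} we complete the matching by the absorbing method~\cite{RRS}. As in~\cite{CP}, we then treat non-extremal graphs (Section~\ref{sec:nonext}) and extremal graphs (Section~\ref{sec:ext}) separately. Section~\ref{sec:final} combines the two cases, and shows that the exact formula does not extend to all $d$.

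\section{Good weightings}\label{sec:weights}

Throughout, $G$ is a bipartite graph with classes $A,B$ and an edge colouring $\chi$. We write $\alpha\ll\beta$ if $\alpha$ is sufficiently small in terms of $\beta$. Unless stated otherwise, implicit constants may depend on the fixed parameters. We use the inequalities of Chernoff and McDiarmid~\cite{McD} in their standard forms.

Given edge weights $x_e\ge0$, let $x(v)$, $x(c)$ and $x(v,c)$ be the total weight of the edges at the vertex $v$, of colour $c$, and at $v$ of colour $c$, respectively. For sets of vertices $Z$ and colours $S$, let $x(Z,S)=\sum_{v\in Z,c\in S}x(v,c)$.

\begin{definition*}
Let $0<\eps\le1/2$ and $n=|V(G)|/2$. A weighting $x$ of $G$ is \emph{$\eps$-good} if
\begin{itemize}
\item[(W1)] $\eps/n\le x_e\le1/(\eps n)$ for every edge $e$;
\item[(W2)] $x(c)\le1-\eps$ for every colour $c$;
\item[(W3)] $\sum_{uv\in E(H)}x_{uv}(\phi_u-\phi_v)^2\ge\eps\sum_v\phi_v^2$ for every component $H$ of $G$ and every $\phi\in\mathbb R^{V(H)}$ with sum zero.
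\end{itemize}
It is \emph{perfect} if $x(v)=1$ for every vertex $v$.
\end{definition*}

\begin{theorem}\label{thm:weights}
Suppose $1/n\ll\eps$. If $G$ has $2n$ vertices and a perfect $\eps$-good weighting, then $G$ has a rainbow perfect matching.
\end{theorem}

Only the edges inside $Z$ are counted twice in $x(Z,S)$, so an $\eps$-good weighting satisfies
\begin{equation}\label{eq:small}
x(Z,S)\le(1-\eps)|S|+|Z|^2/(\eps n)\;.
\end{equation}
We begin with two selection lemmas.

\begin{lemma}\label{lem:LLL}
Let $X_1,\dots,X_m$ be random sets of size at most $r$ such that $\sum_i\bP(p\in X_i)\le1/(8r)$ for every element $p$. Then they have possible values that are pairwise disjoint.
\end{lemma}
\begin{proof}
Sample the sets independently. For each $i$ we have $\sum_{j\ne i}\bP(X_i\cap X_j\ne\emptyset)\le1/8$. So each event $X_i\cap X_j\neq\emptyset$ has probability at most $1/8$, and the probabilities of the events it depends on sum to at most $1/4$. Under these conditions the asymmetric local lemma~\cite{MR} says that all the events can be avoided.
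\end{proof}

Let $E_1,\dots,E_m$ be sets of edges, where some edges have one end designated as their \emph{tip}. A \emph{system} for these sets is a choice of edges $e_i\in E_i$ with distinct colours and distinct tips.

\begin{lemma}\label{lem:hall}
Suppose that $E_1,\dots,E_{m-1}$ have a system but $E_1,\dots,E_m$ do not. Then there are $J\subseteq[m]$ with $m\in J$ and a set $U$ of at most $2m$ vertices such that the edges of $\bigcup_{i\in J}E_i$ with no tip in $U$ have fewer than $|J|$ colours.
\end{lemma}
\begin{proof}
Let $e_1,\dots,e_{m-1}$ be a system. Start with $J=\{m\}$ and with $U$ the set of its tips. Suppose that some $f\in E_i$, $i\in J$, has no tip in $U$ and a colour outside $\{\chi(e_j):j\in J\sm\{m\}\}$. If $\chi(f)=\chi(e_j)$ for some $j$, put $f_j=f$, add $j$ to $J$, add the tip of $f$ to $U$, and repeat. Otherwise, choose $f$ for $E_i$. If $i\ne m$ this frees the colour of $f_i$, which we choose for the earlier set it came from, and so on back to $E_m$. This would give a system for all $m$ sets. So the process stops with $J$ and $U$ as required.
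\end{proof}

The next lemma restores a perfect good weighting after a few colours are deleted, provided that we also remove a small set of vertices that depend on the deleted colours.

\begin{lemma}\label{lem:delete}
Suppose $1/n\ll\gamma\ll\theta\ll\eps$. Let $G$ have $2n$ vertices and an $\eps$-good weighting $x$ with $|x(v)-1|\le\theta$ for all $v$. Let $T_0$ be a set of at most $\gamma n$ colours. Then there are a set of colours $T\supseteq T_0$ and a set of vertices $Z$, with $|Z|\le|T|\le6|T_0|/\eps$, such that:
\begin{itemize}
\item[(D1)] $x(z,T)\ge1-2\theta$ for every $z\in Z$;
\item[(D2)] if $V_0\supseteq Z$, $|V_0|\le\sqrt\gamma n$ and $H-V_0$ is balanced for every component $H$ of $G$, then the graph $G'$ obtained by deleting $V_0$ and all edges with colours in $T$ has a perfect $\theta^2$-good weighting.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\cl(S)$ be the set of vertices with weight at most $\theta$ on colours outside $S$. Applying~\eqref{eq:small} to subsets of $\cl(S)$ of size at most $\theta\eps n$ shows that $|\cl(S)|\le(1-2\eps/3)|S|$ whenever $|S|\le\theta^2n$. Among the sets $T\supseteq T_0$ of size at most $\theta^2n$, choose one that maximises $|\cl(T)|-(1-\eps/2)|T|$, and let $Z=\cl(T)$. The maximum lies between $-|T_0|$ and $-\eps|T|/6$. This gives the size bounds, and (D1) is clear.

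Fix $V_0$, and let $D\subseteq V(G')$ have size at most $\theta^4n$. We claim that there are numbers $f(v,c)$, for $v\in D$ and $c\notin T$, with
\begin{equation}\label{eq:flow}
0\le f(v,c)\le x(v,c)/\theta,\qquad\sum_cf(v,c)=1,\qquad\sum_vf(v,c)\le1-\eps/2\;.
\end{equation}
By the max-flow min-cut theorem, we need $|D'|\le(1-\eps/2)|S|+\sum_{c\notin T\cup S}x(D',c)/\theta$ for all $D'\subseteq D$ and all $S$. We may assume that $|S|\le\theta^2n/2$. By the choice of $T$, at most $(1-\eps/2)|S|$ vertices of $D'$ lie in $\cl(T\cup S)$. Each other vertex of $D'$ contributes at least $1$ to the sum, which proves the claim.

Let $m=\lceil1/\theta\rceil$ and $T_1=T$. For $i\le m+1$, let $D_i=\{v\in V(G'):x(v,T_i)\ge\theta\}$, let $f_i$ satisfy~\eqref{eq:flow} for $D_i$, and let $T_{i+1}=T_i\cup\{c:\sum_vf_i(v,c)\ge\theta\}$. We have $|D_i|\le2|T_i|/\theta$ and $|T_{i+1}|\le|T_i|+|D_i|/\theta$, so all these sets have size at most $\theta^4n$. For an edge $e$ of $G'$ of colour $c$, let
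$$
x^i_e=\begin{cases}
x_ef_i(v,c)/x(v,c)&\text{if }e\cap D_i=\{v\},\\
x_e&\text{if }e\cap D_i=\emptyset\text{ and }c\notin T_{i+1},\\
0&\text{otherwise.}
\end{cases}
$$
Then $x^i(c)\le1-\eps/2$ for all $c$. Every vertex has $x$-weight at most $\theta^2$ towards $V_0\cup D_i$. Hence $x^i(v)\le1+2\theta$ for all $v\in V(G')$, and $x^i(v)\ge1-3\theta$ unless $v\in D_{i+1}\sm D_i$. This exception occurs for at most one $i$. So the weighting $y=\theta x+\frac1m\sum_{i\le m}x^i$ of $G'$ satisfies
$$
\theta x\le y\le2x/\theta,\qquad|y(v)-1|\le4\theta,\qquad y(c)\le1-\eps/3\;.
$$

Put $y=0$ on the deleted edges. Then $y=(1+\theta)x$ outside a set of edges of $x$-weight at most $4\theta^4n$, so $\sum_e(y_e-(1+\theta)x_e)^2\le16\theta^2/\eps\le\theta$. Let $\phi$ be supported on some $H-V_0$ and have sum zero. By (W3), $2\sum x_{uv}\phi_u\phi_v\le(1+\theta-\eps)\|\phi\|^2$. By Cauchy--Schwarz,
$$
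\sum_{uv}y_{uv}(\phi_u-\phi_v)^2\ge\big(1-4\theta-(1+\theta)(1+\theta-\eps)-\sqrt\theta\big)\|\phi\|^2\ge\frac\eps2\|\phi\|^2\;.
$$
Let $\psi_a=1-y(a)$ for $a\in A\sm V_0$ and $\psi_b=y(b)-1$ for $b\in B\sm V_0$. This vector sums to zero on each $H-V_0$, as these graphs are balanced. So the equations $\sum_uy_{uv}(\phi_v-\phi_u)=\psi_v$ have a solution with $\|\phi\|\le2\|\psi\|/\eps\le8\theta\sqrt{2n}/\eps$. It satisfies
$$
y(v)|\phi_v|\le4\theta+\Big(\sum_uy_{uv}^2\Big)^{1/2}\|\phi\|\le4\theta+\frac{2\|\phi\|}{\sqrt{\theta\eps n}}\le\frac{\theta^{1/3}}2\;.
$$
The weighting $y_{ab}(1+\phi_a-\phi_b)$ is perfect. It is within a factor $1\pm2\theta^{1/3}$ of $y$, so it is $\theta^2$-good.
\end{proof}

\section{Almost perfect matchings}\label{sec:almost}

\subsection{A rounding lemma}

Let $\cF$ be a bipartite graph with classes $V,C$. Let $\Pi$ be the polytope of non-negative edge weightings $y$ with $y(v)=1$ for $v\in V$ and $y(c)\le1$ for $c\in C$. A \emph{direction} is a real edge weighting that sums to zero at every vertex, except possibly at two vertices of $C$; the sums at these two are then opposite. Given $y^0\in\Pi$, a \emph{test} is a polynomial $f$ that is concave along every direction and satisfies $|\partial f/\partial y_e|\le a_e$ on $\Pi$, where $a_e\le n^{-0.09}$ and $\sum_ea_ey^0_e\le\log n$.

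We use dependent rounding~\cite{GKPS}, cutting long paths into short pieces as in~\cite{CVZ,CCHMP}. All cuts are made in $C$, where there is slack, so no vertex of $V$ is lost.

\begin{lemma}\label{lem:round}
Suppose $1/n\ll\eps$ and $|C|\le10n$. Let $y^0\in\Pi$ satisfy $y^0(c)\le1-\eps$ for every $c\in C$ of degree at least two. Given at most $n^3$ tests, there is an integral $Y\in\Pi$ with $f(Y)\le f(y^0)+n^{-0.04}$ for each of them.
\end{lemma}
\begin{proof}
Let $L=\lceil\log^4n\rceil$. We modify $y=y^0$ in rounds. Call $c\in C$ a \emph{leaf} if at most one edge at $c$ has positive weight; leaves remain leaves. In each round, take a cycle of edges of non-integral weight or, if there is none, a maximal path of such edges. The ends of such a path are leaves. Let $s$ be the minimum of $1/L$ and the weights of the chosen edges. Number consecutively the vertices of $C$ on the cycle, or in the interior of the path, and cut at those in a uniformly random residue class modulo $L$. Each piece has at most $4L$ edges. On each piece in turn, add $s$ and $-s$ alternately, starting with a uniformly random sign. Each such step is along a direction.

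We stop when $y$ is integral, and we \emph{fail} if a round ends with $y(c)>1-\eps/2$ for some non-leaf $c$. Until then $y\in\Pi$. Each round either has $s=1/L$, and increases $\sum y_e^2$ by at least $L^{-2}$ in expectation, or removes an edge from the support with probability at least $1/2$. So the process ends almost surely.

Fix $c\in C$. Let $\kappa=\sqrt L/4$ and $\Psi=\exp\big(\kappa y(c)-\frac14\sum_{e\ni c}y_e^2\big)$. A round that passes through $c$ cuts there with probability $1/L$, and otherwise leaves $y(c)$ unchanged. So it multiplies $\Psi$, in expectation, by at most
$$
e^{-s^2/2}\Big(\big(1-\tfrac1L\big)\cosh(s/2)+\tfrac1L\cosh(2\kappa s)\Big)\le e^{-s^2/2}\Big(1+\frac{s^2}4+\frac{4\kappa^2s^2}L\Big)\le1\;.
$$
Thus $\Psi$ is a supermartingale until $c$ becomes a leaf, and we fail with probability at most $10n\exp(1/4-\kappa\eps/2)=o(1)$.

Fix a test $f$. Let $\lambda=n^{0.045}$ and $g(y)=\lambda f(y)+8L\lambda^2\sum_ea_e^2y_e(1-y_e)$. Consider the step on a piece $Q$, and let $q=8L\lambda^2s^2\sum_{e\in Q}a_e^2$. By concavity, the two possible new values of $g$ have mean at most $g(y)-q$. As $8L\lambda a_e\le1$, half their difference is some $h\le2\lambda s\sum_{e\in Q}a_e$, so $\cosh h\le e^{h^2/2}\le e^q$. Hence $e^g$ is a supermartingale. Since $g\ge\lambda f$ and $g(y^0)\le\lambda f(y^0)+8L\log n$, the final value of $f$ exceeds $f(y^0)+n^{-0.04}$ with probability at most $\exp(8L\log n-n^{0.005})$. A union bound completes the proof.
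\end{proof}

\subsection{Covering most vertices}

\begin{lemma}[Ehard, Glock, Joos~{\cite[Theorem 1.2]{EGJ}}, with $r=3$ and $\delta=1/20$]\label{lem:EGJ}
Let $\kappa=1/9000$ and let $\Delta$ be large. Consider a $3$-uniform hypergraph with edge set $E$, degrees at most $\Delta$, codegrees at most $\Delta^{0.95}$ and $|E|\le\exp(\Delta^{\kappa^2})$. Given at most $\exp(\Delta^{\kappa^2})$ functions $\omega:E\to\mathbb R_{\ge0}$ with $\omega(E)\ge\Delta^{1.05}\max_e\omega(e)$, there is a matching $M$ with $\omega(M)=(1\pm\Delta^{-\kappa})\omega(E)/\Delta$ for each of them.
\end{lemma}

Each vertex will be given a set of edges through which it can later be absorbed.

\begin{definition*}
A \emph{star} at $v$ is the set of all edges of $G$ of one colour at $v$, provided that there are at least $n^{0.8}$ of them. The \emph{thin fan} at $v$ is the set of all edges at $v$ whose colour appears at most $n^{0.95}$ times at $v$, provided that there are at least $n/\log n$ of them. A \emph{fan} is a star or a thin fan.
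\end{definition*}

\begin{lemma}\label{lem:cover}
Suppose $1/n\ll\eps$ and let $\beta=n^{-1/20000}$. Let $|A|=|B|=n$, and let $G$ have at most $5n$ colours, each on at most $n/\eps$ edges. Let $G'\subseteq G$ have at least $n$ vertices and a perfect $\eps$-good weighting $x$. Then there are a rainbow matching $M$ in $G'$ and a fan $\sigma_v$ of $G$ at each $v\in V(G')$ such that, with $U=V(G')\sm V(M)$ and $\pi_v(u)=\mathbf 1[vu\in\sigma_v]/|\sigma_v|$:
\begin{itemize}
\item[(C1)] the stars $\sigma_v$ have distinct colours, all appearing in $G'$, and an edge of $M$ with the colour of a star $\sigma_v$ contains $v$;
\item[(C2)] $|U|\le\beta n$;
\item[(C3)] $\sum_v\pi_v(u)\le2\log n$ and $\sum_{v\in U}\pi_v(u)\le\beta$ for every $u\in V(G)$;
\item[(C4)] each colour appears at most $\beta n$ times in total in the thin fans $\sigma_v$ with $v\in U$.
\end{itemize}
\end{lemma}
\begin{proof}
Say that $v$ \emph{owns} an edge $e\ni v$ of $G'$ if $x(v,\chi(e))\ge n^{-0.1}$. Each vertex lies in $O(n^{0.2})$ edges that are owned by both ends. We discard these, losing weight $O(n^{-0.8})$ at each vertex. Let $s(v,c)$ be the weight of the remaining edges of colour $c$ owned by $v$; it is zero or at least $n^{-0.1}/2$. Let $s(v)=\sum_cs(v,c)$, and let $w(c)$ be the weight of the unowned edges of colour $c$. Call $v$ \emph{full} if $s(v)>1-\eps/2$.

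Let $\cF$ join each $v\in V(G')$ to the colours $c$ with $s(v,c)>0$ and, if $v$ is not full, to a new element $c_v$. For full $v$ put $y^0_{vc}=s(v,c)/s(v)$. For other $v$ put $y^0_{vc}=s(v,c)$ and $y^0_{vc_v}=1-s(v)$. Every colour satisfies $y^0(c)\le\sum_vs(v,c)+\eps/2$, so $1-y^0(c)\ge w(c)+\eps/2$. Define
$$
\xi_c=\frac{1-y(c)}{1-y^0(c)},\qquad\xi_{vc}=\frac{y_{vc}}{y^0_{vc}},\qquad
\xi_v=\begin{cases}1&\text{if $v$ is full,}\\ y_{vc_v}/y^0_{vc_v}&\text{otherwise.}\end{cases}
$$
These functions equal $1$ at $y^0$, and on $\Pi$ we have $\xi_c,\xi_v\le2/\eps$ and $\xi_{vc}\le2n^{0.1}$. Let $m(v,c)$ be the number of edges of $G$ of colour $c$ at $v$. Consider the following functions:
\begin{itemize}
\item[(i)] $\pm\sum x_{vu}\xi_u/s(v,c)$, over the edges of a given colour $c$ owned by a given $v$;
\item[(ii)] $\pm\sum x_{vu}\xi_{u\chi(vu)}$, over the edges at a given $v$ that are owned by their other end $u$;
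\item[(iii)] $-\sum x_{vu}\xi_u\xi_{\chi(vu)}$, over the unowned edges at a given $v$;
\item[(iv)] $\sum x_{vu}\xi_v\xi_u$, over the unowned edges of a given colour;
\item[(v)] $\frac1n\big(\sum_{v,c}s(v,c)\xi_{vc}+\sum_cw(c)\xi_c\big)$;
\item[(vi)] $\sum y_{v\chi(vu)}/m(v,\chi(vu))$, over the edges $vu$ of $G$ at a given $u$ with $v\chi(vu)\in E(\cF)$.
\end{itemize}
Each has derivative bounds $a_e=O(n^{-0.1})$ with $\sum a_ey^0_e=O(1)$. Only (iii) and (iv) are not affine. Along a direction, $\xi_u$ and $\xi_c$ never move in opposite senses, and $\xi_u$ and $\xi_v$ never move in the same sense if $u\neq v$. So all these functions are tests. From now on we evaluate at the point $Y$ given by Lemma~\ref{lem:round}.

If $Y$ assigns a colour to $v$, let $\sigma_v$ be the star of that colour at $v$. Otherwise $v$ is not full, so it has weight at least $\eps/3$ on colours with $x(v,c)<n^{-0.1}$. Those with $m(v,c)>n^{0.95}$ account for at most $n^{-0.05}$ of this weight. So the thin fan at $v$ exists, and we take it as $\sigma_v$. Function (vi) is $O(1)$ at $y^0$, which gives the first part of (C3).

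For an edge $vu$ of colour $c$, let $x'_{vu}=x_{vu}\xi_{vc}\xi_u$ if $v$ owns it, and $x'_{vu}=x_{vu}\xi_v\xi_u\xi_c$ if it is unowned. By (i), the edges owned by $v$ have $x'$-weight within $n^{-0.04}$ of $s(v)$ if $v$ is full, and within $n^{-0.04}$ of $1-Y_{vc_v}$ otherwise. By (ii) and (iii), the other edges at $v$ have $x'$-weight at least $\xi_v(1-s(v))-O(n^{-0.04})$. Hence $x'(v)\ge1-O(n^{-0.04})$. By (i) and (ii), the edges at $v$ owned by either end have $x'$-weight at most $1+O(n^{-0.04})$. By (iv), the unowned edges of colour $c$ have $x'$-weight at most $\xi_c(w(c)+n^{-0.04})\le1$. By (i), (iv) and (v), the average of $x'(v)$ is at most $1+O(n^{-0.04})$.

It follows that only $O(n^{0.98})$ vertices have $x'(v)>1+n^{-0.02}$. At each of them, scale down the unowned edges until $x'(v)\le1+n^{-0.02}$. Unowned edges have weight $O(1/n)$, so afterwards $x'(v)=1\pm O(n^{-0.02})$ for all $v$.

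Extend each unowned edge to a triple by adding its colour, and each owned edge by adding a new element of its own. Keep the triple of $e$ with probability $x'_e\sqrt n$, independently. By Chernoff's inequality, we may assume that all degrees are at most $\Delta=(1+n^{-0.01})\sqrt n$, that the vertices of $G'$ have degree at least $(1-n^{-0.01})\sqrt n$, and that all codegrees are $O(n^{0.4})$. An owned edge with $x'_e>0$ has the colour that $Y$ assigns to its owner, and an unowned one has an unassigned colour. So every matching of this hypergraph gives a rainbow matching satisfying (C1).

Take the functions $\phi(v)=1$; $\phi(v)=\pi_v(u)$ for each $u$; and, for each $c$, the number of edges of colour $c$ in $\sigma_v$ if this fan is thin, and zero otherwise. Apply Lemma~\ref{lem:EGJ} with $\omega(e)=\sum_{v\in e\cap V(G')}\phi(v)$ for those $\phi$ with $\sum\phi\ge n^{0.03}\max\phi$. Then every $\phi$ on our list satisfies
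$$
\sum_{v\in U}\phi(v)\le2n^{-1/18000}\sum_v\phi(v)+n^{0.03}\max_v\phi(v)\;,
$$
and (C2)--(C4) follow.
\end{proof}

\section{Absorbers}\label{sec:abs}

In this section $x$ is a perfect $\eps$-good weighting of $G$. So $|A|=|B|=n$, all degrees are at least $\eps n$, and each colour is on at most $n/\eps$ edges. By repeatedly merging two colours of weight at most $1/4$, we may assume that there are at most $5n$ colours. Choose constants
$$
1/n\ll\eta_1\ll\theta\ll\eta_0\ll1/R\ll1/t\ll\eps\;,
$$
with $R$ an integer and $t$ an odd integer, and let $\rho=n^{-10^{-6}}$.

\subsection{Gadgets}

We need paths whose colours can be set aside without depriving other vertices of the colours they depend on. A \emph{node} is a vertex or a colour. Let $\cN$ be the graph on the nodes that joins $v$ to $c$ if $x(v,c)\ge\eta_1$. Two nodes are \emph{near} if their distance in $\cN$ is at most $3R$. Each node is near $O(1)$ nodes.

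Let $N(v)=\{c:x(v,c)\ge\eta_0\}$ and $N(Z)=\bigcup_{v\in Z}N(v)$. Call $v$ \emph{hard} if $x(v,N(v))\ge1-\eps/4$. By~\eqref{eq:small}, every set $Z$ of at most $R$ hard vertices has $|Z|\le(1-\eps/2)|N(Z)|$. Call such a set \emph{tight} if $|N(Z)|=|Z|+1$; then $|N(Z)|\le2/\eps$. If $Z,Z'$ are tight and $N(Z)$ meets $N(Z')$, then $|N(Z)\cap N(Z')|\ge|Z\cap Z'|+1$, so $Z\cup Z'$ is tight.

Hence, for each vertex $v$, the maximal sets $N(Z)$ with $Z$ tight and $v\notin Z$ are disjoint. Adding singletons, we obtain a partition of the colours into \emph{$v$-classes}. Each $v$-class $\Gamma$ satisfies
\begin{equation}\label{eq:class}
|\Gamma|\le2/\eps\qquad\text{and}\qquad x(v,\Gamma)\le1-\eps\;.
\end{equation}
The second bound follows from (W2) for singletons, and from~\eqref{eq:small} applied to $Z\cup\{v\}$ if $\Gamma=N(Z)$.

By a \emph{walk} we mean a walk $u_0u_1\dots u_t$ in $G$ with $u_0\in B$, and we write $e_i=u_{i-1}u_i$.

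\begin{definition*}
A \emph{gadget} is a walk with distinct vertices such that:
\begin{itemize}
\item[(G1)] for $1\le i<t$, either $\chi(e_i)$ and $\chi(e_{i+1})$ are in different $u_i$-classes, or they are equal and $1<i<t-1$;
\item[(G2)] the colours of non-consecutive edges are not near.
\end{itemize}
\end{definition*}

If $P$ is a gadget and $Z$ is a set of at most $R$ hard vertices outside $P$, then
\begin{equation}\label{eq:local}
|N(Z)\sm\chi(P)|\ge|Z|\;.
\end{equation}
Indeed, we may assume that $Z\cup N(Z)$ is connected in $\cN$. By (G2), $N(Z)\cap\chi(P)\subseteq\{\chi(e_i),\chi(e_{i+1})\}$ for some $i$. So~\eqref{eq:local} can only fail if $Z$ is tight and these are two distinct colours of $N(Z)$, contrary to (G1).

Only $O(n^t)$ walks repeat a vertex or violate (G2). The next lemma deals with (G1).

\begin{lemma}\label{lem:walks}
For any edges $e,e'$ in the same component of $G$, there are $\Omega(n^{t-3})$ walks that satisfy (G1) and have $e_1=e$ and $e_t=e'$.
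\end{lemma}
\begin{proof}
Give the edges of the component the probability measure proportional to $x$. Define a random move at $v$ as follows. From an edge at $v$ whose colour $c$ lies in the $v$-class $\Gamma$, go to the edge $f\ni v$ with probability $x_f$ if $\chi(f)\notin\Gamma$, and with probability $x_fx(v,\Gamma)/x(v,c)$ if $\chi(f)=c$. This move is reversible. Let $K_A$ be the Markov operator that moves at the end in $A$, and let $\bE_A$ be conditional expectation given that end. Define $K_B$ and $\bE_B$ likewise.

On the edges at $v\in A$ we have $K_A-\bE_A=\sum_\Gamma x(v,\Gamma)P_\Gamma$, where $P_\Gamma$ acts on the edges with colours in $\Gamma$ by averaging within each colour and subtracting the average over $\Gamma$. The $P_\Gamma$ are mutually orthogonal projections that vanish on constants. So~\eqref{eq:class} gives $\|K_Ah-\bE_Ah\|\le(1-\eps)\|h-\bE_Ah\|$ in $L^2$, and similarly for $B$.

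Let $h$ have mean zero, and put $h'=K_Ah$, $p=\|h-\bE_Ah\|$ and $q=\|h'-\bE_Bh'\|$. Then $\|K_Bh'\|^2\le\|h\|^2-\eps(p^2+q^2)$. As $\bE_Ah=\bE_Ah'$, (W3) gives $\sqrt\eps\|\bE_Ah\|\le\|\bE_Ah'-\bE_Bh'\|\le p+q$. Hence $\|h\|^2\le3(p^2+q^2)/\eps$, and so $\|K_BK_Ah\|^2\le(1-\eps^2/3)\|h\|^2$.

Let $E'$ be the set of edges that can occur as $e_3$ if $e_1=e$ and the class changes at both $u_1$ and $u_2$. By~\eqref{eq:class} there are at least $\eps^2n$ choices of $u_2$, and $E'$ has measure at least $\eps^3$. Define $E''$ from $e'$ in the same way. Run the stationary chain $e_3,\dots,e_{t-2}$, moving alternately in $A$ and $B$. It starts in $E'$ and ends in $E''$ with probability at least $\eps^6-(1-\eps^2/3)^{(t-5)/4}\ge\eps^6/2$. By~\eqref{eq:class}, the probability that some move, at $v$ say, keeps a colour $c$ with $x(v,c)<\eta_0$ is at most $2t\eta_0/\eps\le\eps^6/4$. Every trajectory without such a move has probability $O(n^{-(t-3)})$, and the lemma follows.
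\end{proof}

\subsection{Selecting the gadgets}

Let $C$ be a set of colours. A fan $\sigma$ at $a\in A$ \emph{reaches} a gadget \emph{through $C$} if $au_0\in\sigma$ and either $\sigma$ is a star or $\chi(au_0)\in C\cup\{\chi(e_1)\}$. For a fan at $b\in B$ we use $u_t$ and $e_t$ instead.

\begin{lemma}\label{lem:absorb}
There are a family $\cP$ of gadgets, a rainbow matching $M_0$, a subgraph $G'$ on $2n-o(n)$ vertices and sets of colours $C_1,\dots,C_6$ such that:
\begin{itemize}
\item[(A1)] the vertex sets of $M_0$, $G'$ and the members of $\cP$ partition $V(G)$, and their colour sets and $C_1,\dots,C_6$ are pairwise disjoint;
\item[(A2)] $G'$ has a perfect $\theta^2$-good weighting;
\item[(A3)] if $\sigma,\sigma'$ are fans at vertices $a\in A$, $b\in B$ of $G'$ in the same component of $G$, and $i,j\in[6]$, then at least $\rho^9|\sigma||\sigma'|/n$ members of $\cP$ are reached by $\sigma$ through $C_i$ and by $\sigma'$ through $C_j$.
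\end{itemize}
\end{lemma}
\begin{proof}
Say that a colour $c$ is \emph{tied} to a vertex $u$ if $c$ is near $u$, or if more than $n/\log n$ edges at $u$ have a colour near $c$. By double counting, each vertex has $O(\log n)$ tied colours and each colour is tied to $O(\log n)$ vertices. An edge $vu$ is \emph{blocked for $v$} if its colour is tied to $u$ and appears fewer than $\rho^2n$ times at $u$. Call $v$ \emph{bad} if at least $n/(2\log n)$ edges are blocked for $v$. There are $O(\rho^2n\log^2n)$ bad vertices, and each of them sees $\Omega(n/\log^2n)$ distinct colours.

\medskip\noindent\emph{Step 1: choosing colours.}
Independently mark each colour with probability $\rho$ and give it a uniformly random label in $\{0,\dots,6\}$. Let $C_i$ consist of the marked colours with label $i$ that are near no other marked colour. By McDiarmid's inequality, with high probability every bad vertex sees $\Omega(\rho n/\log^2n)$ colours of $C_0$.

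Fix $i,j$ and fans $\sigma,\sigma'$ at vertices $a\in A$, $b\in B$ that are in the same component and are not bad. Let $\cG$ be the set of gadgets that are reached as in (A3) and have no node near a marked colour. There are at most $W=|\sigma||\sigma'|n^{t-1}$ walks with $au_0\in\sigma$ and $bu_t\in\sigma'$. The \emph{trace} of such a walk consists of its nodes, together with $\chi(au_0)$ if $\sigma$ is thin and $\chi(bu_t)$ if $\sigma'$ is thin. By the definition of fans, each node lies in $O(n^{-0.04}W)$ traces.

We choose $u_0$ and $e_1$ as follows. If $\sigma$ is a star, take any $au_0\in\sigma$ and any $e_1\ni u_0$. If $\sigma$ is thin, take $au_0\in\sigma$ not blocked for $a$, with colour $c$ say. If $c$ appears at least $\rho^2n$ times at $u_0$, take $e_1$ of colour $c$. Otherwise $c$ is not tied to $u_0$; then take $e_1$ with a colour that is not near $c$, and call $c$ \emph{required}. This gives at least $\rho^2n|\sigma|/2$ choices. Do the same for $u_t$ and $e_t$. By Lemma~\ref{lem:walks} we obtain $\Omega(\rho^4W)$ walks satisfying (G1).

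Discard the $O(n^t)$ walks that are not gadgets, and those in which a required colour is near a node of the walk or near the other required colour. A required $\chi(au_0)$ is near neither $u_0$ nor $\chi(e_1)$. So, by fixing $u_0$ (or $u_t$) and counting as for traces, we see that $O(n^{-0.04}W)$ walks are discarded. Each remaining walk lies in $\cG$ with probability $\Omega(\rho^2)$.

Changing the mark and label of $c$ alters $|\cG|$ by at most the number $q_c$ of traces with a node near $c$. We have $q_c=O(n^{-0.04}W)$ and $\sum_cq_c=O(W)$. By McDiarmid's inequality, with high probability $|\cG|=\Omega(\rho^6W)$ for all choices of $\sigma,\sigma',i,j$.

\medskip\noindent\emph{Step 2: choosing gadgets.}
Sample $\lfloor\rho^2n\rfloor$ sequences independently and uniformly from $(B\times A)^{(t+1)/2}$. Let $\cP$ consist of the samples that are gadgets and have no node near a marked colour or near a node of another sampled gadget. A sample is a gadget containing a given node with probability $O(1/n)$, so $\bE|\cP\cap\cG|=\Omega(\rho^8|\sigma||\sigma'|/n)$, which exceeds $n^{0.59}$. Members of $\cP$ have disjoint sets of nodes, so changing one sample changes $O(1)$ members. By McDiarmid's inequality, with high probability the bound in (A3) holds whenever $a,b$ are not bad.

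An \emph{object} is a member of $\cP$ or a colour in $C_0\cup\dots\cup C_6$. Write $\chi(g)$ for the set of colours of an object $g$, and $D(g)$ for the set of nodes within distance $R$ of $\chi(g)$ in $\cN$. The sets $D(g)$ are disjoint. The \emph{light weight} between a vertex $v$ and a colour $c$ is $x(v,c)$ if $x(v,c)<\eta_1$, and zero otherwise. Let $\lambda_g(p)$ be the total light weight between a node $p$ and $D(g)$. With high probability, every node $p$ satisfies
\begin{equation}\label{eq:light}
\sum_g\min\{\lambda_g(p),2R\eta_1\}\le\theta\;.
\end{equation}
To see this, extend the sum to all marked colours and sampled gadgets. It becomes a sum of independent variables in $[0,2R\eta_1]$ with total mean $O(\rho)$. So it exceeds $\theta$ with probability at most $(O(\rho))^{\theta/(2R\eta_1)}\le n^{-2}$. Fix an outcome with all these properties.

\medskip\noindent\emph{Step 3: covering the affected vertices.}
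The gadgets use $O(\rho^2n)$ vertices. So we can greedily cover the bad vertices outside $\cP$ by a rainbow matching $M_1$ that avoids $\cP$ and has colours in $C_0$. Apply Lemma~\ref{lem:delete} to the set $T_0$ of colours of all objects, obtaining $T$ and $Z$ of size $o(n)$. Let $V_1=V(\cP)\cup V(M_1)$. For $z\in Z\sm V_1$, let $E_z$ be the set of edges at $z$ whose colour is in $T\sm T_0$ and whose other end, the tip, is outside $Z\cup V_1$. If these sets have a system, we add it to $M_1$ to form $M_0$, and (D2) provides $G'$.

Suppose that they have none. By Lemma~\ref{lem:hall} and (D1), there are $J\subseteq Z\sm V_1$ and $S\subseteq T\sm T_0$ with $|S|<|J|$ and $x(z,S\cup T_0)\ge1-3\theta$ for all $z\in J$. For an object $g$, let $\Sigma_g$ be the set of nodes of $J\cup S$ that are connected to $\chi(g)$ in $\cN[J\cup S\cup\chi(g)]$. Call $g$ \emph{small} if $|\Sigma_g|<R$; then $\Sigma_g\subseteq D(g)$. Otherwise $D(g)$ contains at least $R$ nodes of $J\cup S$. Let $\Sigma$ be the union of $\Sigma_g\cup\chi(g)$ over the small objects, and let $T'$ be the set of colours of the other objects. No edge of $\cN$ joins $\Sigma_g\cup\chi(g)$, for small $g$, to the rest of $J\cup S\cup T_0$. By~\eqref{eq:light}, every node has light weight at most $\theta$ to $\Sigma\cup T_0$.

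If $g$ is small and $z\in\Sigma_g$ is hard, then $N(z)\subseteq\Sigma_g\cup\chi(g)$, because $\eta_0>3\theta$. By~\eqref{eq:local}, which also holds with a single colour in place of $\chi(P)$, the set $\Sigma_g$ has at least as many colours as hard vertices. Let $S'=S\sm\Sigma$, and let $J'$ be $J$ without the hard vertices of $\Sigma$. Then $|S'|<|J'|$ and $|T'|\le2t|J'|/R$.

A vertex of $J'\cap\Sigma$ is not hard, so it has light weight at least $\eps/4-2R\eta_0-4\theta\ge\eps/10$ to $S'$. Each colour has light weight at most $\theta$ to $\Sigma$, so $|J'\cap\Sigma|\le10\theta|J'|/\eps$. Each $z\in J'\sm\Sigma$ has $x(z,S'\cup T')\ge1-4\theta$. Now~\eqref{eq:small} gives
$$
(1-5\theta)(1-10\theta/\eps)|J'|\le(1-\eps)(1+2t/R)|J'|\;,
$$
a contradiction.
\end{proof}

\subsection{Completing the rainbow perfect matching}

\begin{proof}[Proof of Theorem~\ref{thm:weights}]
Apply Lemma~\ref{lem:absorb}, and then Lemma~\ref{lem:cover} to $G'$. In each component of $G$, the set $U$ is balanced and $M$ has $\Omega(n)$ edges. Split $U$ into pairs $(a,b)\in A\times B$, each within one component.

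For each pair, choose edges $a_1b_1,a_2b_2\in M$ in its component, uniformly and independently, and form the three \emph{links} $(a,b_1)$, $(a_1,b_2)$, $(a_2,b)$. For the $i$-th link $(v,w)$, choose uniformly a member of $\cP$ that is reached by $\sigma_v$ through $C_{2i-1}$ and by $\sigma_w$ through $C_{2i}$. The pair \emph{uses} the two edges, the three gadgets, and the colours in $C_1\cup\dots\cup C_6$ that appear on the six edges $vu_0$, $wu_t$.

Let $\alpha_v=\mathbf 1[v\in U]+\beta$. By (C2), the expected number of times that $(v,w)$ is a link is $O((\alpha_v+\alpha_w)/n)$. By (A3), this link chooses a given gadget with probability at most $\rho^{-9}n\pi_v(u_0)\pi_w(u_t)$. By (C3), the expected number of uses of a gadget is therefore
$$
O(\rho^{-9})\sum_{v,w}(\alpha_v+\alpha_w)\pi_v(u_0)\pi_w(u_t)=O(\rho^{-9}\beta\log^2n)=o(1)\;.
$$
An edge $vu_0$ of a thin fan $\sigma_v$ determines the gadget. Summing over $w$ only, it is used $O(\rho^{-9}\alpha_v\log^2n/n)$ times in expectation, and the same holds on the other side. By (C4), each colour is used $O(\rho^{-9}\beta\log^2n)=o(1)$ times in expectation. Each edge of $M$ is used $O(\beta)$ times in expectation.

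With probability $1-o(1)$, the two edges and the three gadgets of a given pair are distinct. Condition on this for each pair. By Lemma~\ref{lem:LLL} with $r=11$, we can make the choices so that nothing is used twice.

Delete the chosen edges from $M$ and add $M_0$. For each link $(v,w)$, add the edges $vu_0,e_2,e_4,\dots,e_{t-1},wu_t$ given by its gadget. For each unused gadget, add $e_1,e_3,\dots,e_t$. The result is a perfect matching. The colour of an edge $vu_0$ is that of the star $\sigma_v$, or a colour of some $C_i$ that is used once, or $\chi(e_1)$, which appears nowhere else in its gadget. The same applies to $wu_t$. By (A1), (C1) and (G2), the matching is rainbow.
\end{proof}

\section{Non-extremal Graphs}\label{sec:nonext}

From now on $|A|=|B|=n$ and $G$ has minimum degree at least $d\ge n/2$. Call $G$ \emph{$\nu$-extremal} if $e(X,Y)\le\nu n^2$ for some $X\subseteq A$, $Y\subseteq B$ of size $\lfloor n/2\rfloor$.

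For $X\subseteq A$ and $Y\subseteq B$, write $\ell=|X|+|Y|-n$ and $p=\min\{|X|,|Y|\}$. Let $r(G)$ be the minimum of $e(X,Y)/\ell$ over the pairs with $\ell>0$. For such a pair, $\ell\le p\le(n+\ell)/2$. Summing degrees over the smaller set and using concavity in $p$, we get
\begin{equation}\label{eq:cut}
e(X,Y)\ge p(d+\ell-p)\ge\min\{\ell d,\Phi(\ell)\},\qquad\text{where }\Phi(\ell)=\tfrac14(n+\ell)(\ell+2d-n)\;.
\end{equation}
Minimising $\Phi(\ell)/\ell$, and noting that $d^2\ge n(2d-n)$, we recover the bound of Csaba~\cite{Csa}:
\begin{equation}\label{eq:csaba}
r(G)\ge\tfrac12\big(d+\sqrt{n(2d-n)}\big)\;.
\end{equation}

\begin{lemma}\label{lem:nonext}
Suppose $1/n\ll\eps,\nu\ll1$ and that $G$ is not $\nu$-extremal. Then $r(G)\ge(1/4+\nu/32)n$, and every $(1-\eps)r(G)$-bounded colouring of $G$ has a rainbow perfect matching.
\end{lemma}
\begin{proof}
Let $\alpha=\nu/8$. If $p>(1/2-2\alpha)n$, then $e(X,Y)\ge\alpha n^2$, as $G$ is not $\nu$-extremal. If $p\le(1/2-2\alpha)n$ and $0<\ell<\alpha n$, then $p(d+\ell-p)\ge\ell n/2$ by concavity. Together with~\eqref{eq:cut} for $\ell\ge\alpha n$, this gives $r(G)\ge(1+\alpha)n/4$. Moreover,
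\begin{equation}\label{eq:expand}
e(X,Y)\ge\alpha np\qquad\text{whenever }\ell\ge-2\alpha p\;,
\end{equation}
because for $p\le(1/2-2\alpha)n$ we then have $d+\ell-p\ge\alpha n$.

By the max-flow min-cut theorem, given $b:V(G)\to\mathbb R_{\ge0}$ with $b(A)=b(B)$, there is a weighting with $0\le x_e\le\kappa$ and $x(v)=b(v)$ if $b(X)-b(B\sm Y)\le\kappa e(X,Y)$ for all $X,Y$. Taking $b=1$ gives a perfect weighting $x^1\le1/r(G)$. For $b(v)=1-\alpha\deg(v)/n$, we have
$$
b(X)-b(B\sm Y)\le\ell+\alpha e(A\sm X,B\sm Y)/n\le\ell+\alpha(p-\ell)\;.
$$
This is at most $p$, and at most $0$ if $\ell<-2\alpha p$. By~\eqref{eq:expand} we may take $\kappa=1/(\alpha n)$. Adding $\alpha/n$ to each edge gives a perfect weighting with $\alpha/n\le x^2\le2/(\alpha n)$.

Let $\eta=\eps\alpha/4$ and $x=(1-\eta)x^1+\eta x^2$. As $r(G)\le n$, every colour has weight at most $1-\eps/2$. Let $W$ be a set of at most $n$ vertices, say with $|W\cap A|\ge|W\cap B|$. By~\eqref{eq:expand} for $W\cap A$ and $B\sm W$, at least $h|W|$ edges leave $W$, where $h=\alpha n/2$. In a graph with this property and maximum degree at most $n$, Cheeger's inequality~\cite{Moh} says that $\sum_{uv}(\phi_u-\phi_v)^2\ge h^2\|\phi\|^2/(2n)$ whenever $\phi$ has sum zero. So $x$ is $(\eta\alpha^3/8)$-good, and Theorem~\ref{thm:weights} applies.
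\end{proof}

\section{Extremal Graphs}\label{sec:ext}

\begin{lemma}\label{lem:ext}
Suppose $1/n\ll\nu\ll1$. Let $G$ be $\nu$-extremal, and edge-minimal with minimum degree at least $d\ge n/2$. Then every $k^*(n,d)$-bounded colouring of $G$ has a rainbow perfect matching.
\end{lemma}

We prove this in the rest of the section, where implicit constants are absolute. Choose $\nu\ll\tau\ll\theta\ll1$ with $1/\theta\in\mathbb N$, and let $\zeta=\sqrt\nu$ and $k=k^*(n,d)$. Extremality implies $d\le(1/2+3\nu)n$, so $n/4\le k\le0.251n$ by~\eqref{eq:kstar}.

\subsection{The partition}

Take $X_1\subseteq A$ and $Y_2\subseteq B$ of size $\lfloor n/2\rfloor$ with $e(X_1,Y_2)\le\nu n^2$, and let $X_2=A\sm X_1$ and $Y_1=B\sm Y_2$. By the minimum degree, $G[X_1,Y_1]$ and $G[X_2,Y_2]$ each miss $O(\nu n^2)$ edges. Every edge has an end of degree exactly $d$, so also $e(X_2,Y_1)=O(\nu n^2)$.

Let $Q$ be the set of vertices with at least $\tau n$ neighbours in each of $X_1\cup Y_1$ and $X_2\cup Y_2$. Put each other vertex of $A$ (of $B$) in $A_i$ (in $B_i$) if most of its neighbours lie in $X_i\cup Y_i$. At most $\zeta n$ vertices are in $Q$ or change index. So $|A_i|,|B_i|=n/2\pm O(\zeta n)$, the graph $H=G[A_1,B_1]\cup G[A_2,B_2]$ has minimum degree at least $(1/2-2\tau)n$, and $G[A_1,B_2]$ and $G[A_2,B_1]$ have $O(\zeta n^2)$ edges and maximum degree at most $2\tau n$.

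The constant weighting $2/n$ of $H$ has vertex weights $1\pm\theta$ and is $1/3$-good. For (W3), note that the second Laplacian eigenvalue of $K_{a,b}$ is $\min\{a,b\}$, and deleting a subgraph of maximum degree $3\tau n$ lowers it by at most $6\tau n$.

An edge with at most one end in $Q$ is \emph{positive} if its ends lie in $A_1\cup B_2\cup Q$, and \emph{negative} if they lie in $A_2\cup B_1\cup Q$. Let $d^+(q)$ and $d^-(q)$ count these edges at $q\in Q$. Both are at least $\tau n/2$, and their sum is at least $0.49n$. Let
$$
\ell^+=|A_1|+|B_2|+|Q|-n,\qquad\ell^-=|A_2|+|B_1|+|Q|-n,\qquad\text{so that }\ell^++\ell^-=|Q|\;.
$$
Suppose that a matching covers $Q$, has exactly $\ell^+$ positive edges, and otherwise consists of negative edges at $Q$ and edges of $H$. Then deleting its vertices balances both components of $H$. Indeed, the difference $|A_1\cup(Q\cap A)|-|B_1|=\ell^+$ drops by one for each positive edge and is unaffected by the other edges.

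The next estimate is where the exact value of $k$ enters. It also shows that the vertices of $Q$ create a surplus of edges.

\begin{lemma}\label{lem:surplus}
Let $Q'\subseteq Q$ and suppose that $\ell=\ell^+-|Q\sm Q'|\ge1$. Then
$$
e(A_1,B_2)+0.7\sum_{q\in Q'}d^+(q)>k(\ell-1)\;.
$$
\end{lemma}
\begin{proof}
Let $X=A_1\cup(Q'\cap A)$ and $Y=B_2\cup(Q'\cap B)$ have sizes $a$ and $b$, so that $a+b=n+\ell$. Let $s=|a-b|/2=O(\zeta n)$ and $\Sigma=\sum_{q\in Q'}d^+(q)$. Each vertex of $X$ has at least $d-n+b=O(\zeta n)$ neighbours in $Y$. As $\zeta\ll\tau$,
$$
e(X,Y)\ge a(d-n+b)+0.99\sum_{q\in Q'\cap A}d^+(q)\;,
$$
and similarly from $Y$. The average of the two bounds is $\Phi(\ell)-s^2+0.495\Sigma$, and the larger is at least $\Phi(\ell)-s^2+(n-d)s$. Combining these with weights $2/3$ and $1/3$, we get $e(X,Y)\ge\Phi(\ell)+sn/7+0.33\Sigma$. On the other hand, $e(X,Y)\le e(A_1,B_2)+1.01\Sigma$.

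It remains to see that $g(\ell)+sn/7>0$, where $g(j)=\Phi(j)-k(j-1)$. If $0\le j\le n$ and $j\equiv n\pmod2$, then $g(j)>0$: this is clear for $j\le1$ and is the definition of $k^*$ otherwise. If $\ell\not\equiv n\pmod 2$, then $s\ge1/2$ and $g(\ell)=\frac12(g(\ell-1)+g(\ell+1))-\frac14>-\frac14$.
\end{proof}

\subsection{Selecting a balancing matching}

We first select a small pool of edges and give them \emph{values}. Divide the colour classes of $G[A_1,B_2]$ into groups. A class with at least $\theta k$ edges forms its own group. The others form groups of fewer than $2\theta k$ edges, at most one of which has fewer than $\theta k$ edges. If this last group exists, select one of its edges and delete the ends; each other group keeps at least $\theta k/2$ edges. Lemma~\ref{lem:LLL}, applied to a uniformly random edge of each of these groups, now gives a matching $P^+$ with one edge from every group. The value of an edge of $P^+$ is the original size of its group divided by $k$. So $P^+$ is rainbow and has total value $e(A_1,B_2)/k$. Select $P^-$ in $G[A_2,B_1]$ in the same way.

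Next, for each $q\in Q$ and each sign in turn, greedily select up to $5/\theta$ edges of that sign at $q$, such that neither the colour nor the other end of a selected edge appears on an edge selected earlier. Call $(q,\pm)$ \emph{rich} if $5/\theta$ edges are found. Altogether $O(\zeta n/\theta)$ edges are selected. Let $T_0$ and $W$ be the sets of their colours and ends. Apply Lemma~\ref{lem:delete} to $H$ and $T_0$ to get $T$ and $Z$, and define the following sets.
\begin{itemize}
\item If $(q,\pm)$ is rich, $E_q^\pm$ consists of the edges selected for it, each with value $\theta$.
\item Otherwise, $E_q^\pm$ consists of the edges of that sign at $q$ whose other end is outside $W\cup Z$. Their colours lie in $T_0$.
\item For $z\in Z$, the set $E_z$ consists of the edges of $H$ at $z$ with colour in $T$ and other end outside $W\cup Z$.
\end{itemize}
In the last two cases the other end is the tip, and each edge has value $(1-2\theta)/k$. Selected edges have no tip.

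In these sets together with $P^+$, \emph{each colour has total value at most $1$}. Indeed, it appears on at most one selected edge, whose value is either at most $2\theta$, or $m/k$ where $m$ edges of $G[A_1,B_2]$ have this colour. Moreover, after the edges with tips in any set of $O(\zeta n/\theta)$ vertices are deleted, $E_q^\pm$ has value at least $0.99d^\pm(q)/k$, and $E_z$ has value at least $1$ by (D1).

For $q\in Q$, let $E_q$ be the union of $E_q^\pm$ over the signs with $d^\pm(q)\ge n/5$. After such a deletion it has value at least $0.99\cdot0.29n/k>1$. By Lemma~\ref{lem:hall}, the sets $E_q$ and $E_z$ have a system. As $\ell^++\ell^-=|Q|$, by symmetry we may assume that it has at most $\ell^+$ positive edges.

Consequently, there are a partition $Q=Q^+\cup Q^-$ and an integer $m\ge0$ such that $|Q^+|+m\le\ell^+$, every $q\in Q^-$ has $d^-(q)\ge n/5$, and the sets
$$
E_z\ (z\in Z),\qquad E_q^+\ (q\in Q^+),\qquad E_q^-\ (q\in Q^-),\qquad m\text{ copies of }P^+
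$$
have a system. Choose them so that $|Q^+|+m$ is as large as possible.

Suppose that $|Q^+|+m<\ell^+$, and add the set $E_0=P^+\cup\bigcup_{q\in Q^-}E_q^+$. There is now no system, since otherwise we could increase $m$ or move a vertex to $Q^+$. Lemma~\ref{lem:hall} gives a subfamily consisting of $E_0$, the sets indexed by some $Z'\subseteq Z$, $Q_1\subseteq Q^+$ and $Q_2\subseteq Q^-$, and at most $m$ copies of $P^+$. After the deletion of $O(\zeta n/\theta)$ tips, its union has at most $|Z'|+|Q_1|+|Q_2|+m$ colours. Let $Q'=Q_1\cup Q^-$, so that $\ell^+-|Q\sm Q'|\ge|Q_1|+m+1$. By Lemma~\ref{lem:surplus}, the value of this union is at least
\begin{align*}
&|Z'|+\frac1k\Big(e(A_1,B_2)+0.99\sum_{q\in Q'}d^+(q)+0.99\sum_{q\in Q_2}d^-(q)\Big)\\
&\qquad>|Z'|+|Q_1|+m+\frac1k\sum_{q\in Q_2}\big(0.29d^+(q)+0.99d^-(q)\big)\;.
\end{align*}
Each term of the last sum is at least $0.29\cdot0.49n+0.7n/5>k$. So the value exceeds the number of colours, a contradiction.

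Hence the system has exactly $\ell^+$ positive edges. If a vertex $z\in Z$ lies on one of its selected edges, discard the edge chosen from $E_z$. What remains is a rainbow matching $M$ of size $O(\zeta n/\theta)$, with colours in $T$, that covers $Q\cup Z$ and balances both components of $H$. By (D2) and Theorem~\ref{thm:weights}, $H-V(M)$ has a rainbow perfect matching with no colour in $T$. Adding $M$ proves Lemma~\ref{lem:ext}.\qed

\section{Proofs of Theorem~\ref{thm:exact} and Theorem~\ref{thm:range}}\label{sec:final}

We first verify~\eqref{eq:kstar}. With $z=2a-n-1$ and $z_0=\sqrt{(n+1)(2d-n+1)}$,
$$
\frac{a(a+d-n)}{2a-n-1}=\frac14\big(\sqrt{n+1}+\sqrt{2d-n+1}\big)^2+\frac{(z-z_0)^2}{4z}\;,
$$
and some admissible $a$ has $|z-z_0|\le2$.

The upper bound comes from graphs of the type used in~\cite{CP,Csa}.

\begin{proposition}\label{prop:upper}
For $n\ge2$ and $n/2\le d\le n$, we have $k(n,d)\le k^*(n,d)$.
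\end{proposition}
\begin{proof}
Let $a$ attain the minimum defining $k^*$, and take $X\subseteq A$, $Y\subseteq B$ of size $a$. Let $G[X,Y]$ be $(a+d-n)$-regular, and let all pairs in $(A\times B)\sm(X\times Y)$ be edges. Then $G$ has minimum degree $d$, and every perfect matching has at least $2a-n$ edges in $G[X,Y]$. Colour $G[X,Y]$ as evenly as possible with $2a-n-1$ colours, and give every other edge its own colour. This colouring is $(k^*+1)$-bounded and has no rainbow perfect matching.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:exact} and~\ref{thm:range}]
The upper bounds follow from Proposition~\ref{prop:upper} and~\eqref{eq:kstar}. For the lower bounds, choose $c\ll\nu\ll1$. We may assume that $G$ is edge-minimal with minimum degree at least $d$. If $G$ is $\nu$-extremal, then Lemma~\ref{lem:ext} and~\eqref{eq:kstar} give both results. Otherwise, Theorem~\ref{thm:range} follows from Lemma~\ref{lem:nonext} and~\eqref{eq:csaba}. If also $d\le(1/2+c)n$, then $k^*(n,d)\le(1/4+\nu/64)n\le(1-\nu/20)r(G)$, and Lemma~\ref{lem:nonext} gives Theorem~\ref{thm:exact}.
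\end{proof}

It is natural to hope that $k=k^*$ whenever $d/n$ is bounded away from $1$. This is false. The reason, as in~\cite{PS}, is that one edge can meet all the edges of another colour.

\begin{proposition}\label{prop:fail}
There are infinitely many pairs $(n,d)$, with $d/n\to5/8$, such that $k(n,d)<k^*(n,d)$.
\end{proposition}
\begin{proof}
For $u\in\mathbb N$, let $k=9u^2+6u+10$, $h=u^2+1$ and $j=3u^2+u+3$, so that $kh=j^2+1$. Let $n=k+h+2j-1$ and $d=n-2j$. For every $a$,
$$
a(a+d-n)-k(2a-n-1)=(a-j-k)^2+1\;,
$$
so $k^*(n,d)=k$. Take the graph of Proposition~\ref{prop:upper} with $a=j+k$, and let $\ell=2a-n$. Then $G[X,Y]$ is $(k-j)$-regular and has $k(\ell-1)+1$ edges. Colour one of them blue. It meets $2(k-j-1)\ge k$ others; colour $k$ of these red. Colour the rest of $G[X,Y]$ with $\ell-2$ colours, each used $k$ times, and give every other edge its own colour. A rainbow perfect matching would need both a red and a blue edge, which is impossible.
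\end{proof}

\section{Further remarks}

\begin{itemize}
\item[1)] For $d>(1/2+c)n$ we have determined $k(n,d)$ only asymptotically. In view of Proposition~\ref{prop:fail}, we ask whether $k(n,d)\ge k^*(n,d)-1$ for $d\le(1-\eps)n$ and large $n$. Our approach would require a version of Theorem~\ref{thm:weights} in which a positive proportion of the colours have weight $1$.
\item[2)] Lemma~\ref{lem:nonext} says more for individual graphs. If $G$ is $d$-regular with $d\ge(1/2+\eps)n$, then $r(G)=d$, so every $(1-o(1))d$-bounded colouring of $G$ has a rainbow perfect matching. This is asymptotically best possible for every such $G$, since $n$ colours are needed.
\item[3)] Our arguments rely on matching vertices to colours, and do not apply to the systems of conflicts studied in~\cite{CP}. We do not know the best constants in that setting.
\end{itemize}

\end{document}
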